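\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\B{\mathbb{B}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\re{\mathrm{Re}\,}
\def\im{\mathrm{Im}\,}
\def\eps{\varepsilon}

\newenvironment{proof}{\trivlist
\item[\hskip\labelsep{\em Proof}\,:]}{\hfill{$\Box$}\endtrivlist}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\title{\huge Exotic Smooth Contours for Plateau's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish a fusion theorem for minimal discs in $\R^3$ with a common boundary curve, and use it to answer the finiteness question for Plateau's problem in the smooth category. There is a regular $C^\infty$ Jordan curve which bounds uncountably many minimal discs. Infinitely many of them are strictly stable and immersed up to the boundary. The total curvature of the curve can be taken as close as desired to $4\pi$, the threshold below which the solution is unique.
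\end{abstract}

\section{Introduction}\label{sec:intro}

Throughout the paper {\em smooth} means $C^\infty$, and smooth curves are regular. Let $\Gamma\subset\R^3$ be a Jordan curve. A {\em minimal disc bounded by} $\Gamma$ is a continuous map $X$ of the closed disc into $\R^3$ which is harmonic and weakly conformal in the interior and takes the boundary circle homeomorphically onto $\Gamma$. If $\Gamma$ is smooth then $X$ is smooth up to the boundary \cite{hil}, and the zeros of $dX$ are its {\em branch points}. We call $X$ {\em stable} if the second variation of area with fixed boundary is non-negative, and {\em strictly stable} if it is positive definite.

By the theorem of Douglas and Rad\'o every smooth Jordan curve bounds a minimal disc. A classical question, discussed at length in \cite{nit-book,dhs}, asks whether it can bound infinitely many.

There is a good deal of evidence for finiteness. The disc is unique when the total curvature of $\Gamma$ is less than $4\pi$ (Nitsche \cite{nit-uni}, see also \cite{lijost}). A real analytic curve bounds finitely many discs of least area (Tomi \cite{tomi}), and Nitsche \cite{nit-fin} and Beeson \cite{beeson} obtained finiteness theorems for real analytic curves of total curvature less than $6\pi$. A generic smooth curve bounds finitely many minimal discs (B\"ohme and Tromba \cite{bt}).

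In the opposite direction, B\"ohme \cite{bohme} found curves of total curvature close to $4\pi$ with any large finite number of solutions. As far as I know, every earlier example with infinitely many solutions gives up one of the hypotheses. The curve of L\'evy and Courant \cite{courant}, whose construction is justified by the bridge principle \cite{white-bridge}, has a singular point. The smooth contours of Morgan \cite{morgan4,morgan3} and of Gulliver and Hildebrandt \cite{gh} lie in $\R^4$ or have several components. We show that no hypothesis has to be given up (see Theorem \ref{th:main}):

\begin{quote}
{\bf Theorem I} {\em For every $\eps>0$ there is a smooth Jordan curve in $\R^3$, of total curvature less than $4\pi+\eps$, which bounds infinitely many strictly stable minimal discs. They are immersed up to the boundary and have pairwise different images.}
\end{quote}

The constant $4\pi$ is optimal by the uniqueness theorem. If one boundary branch point is allowed, the solutions cannot even be counted:

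\begin{quote}
{\bf Theorem II} {\em The same curve bounds $2^{\aleph_0}$ stable minimal discs with pairwise different images, each of which is an immersion except at one boundary point.}
\end{quote}

The method is modelled on the Fusion Theorem of L\'opez \cite{lopez}. He merges countably many minimal surfaces into a single one by adding them one at a time. At each step the Weierstrass data are changed by a Runge type approximation, finitely many conditions (the periods) are restored, and the errors are kept summable. Here the surfaces stay apart, and it is their {\em boundaries} that are merged. The place of the periods is taken by finitely many Taylor coefficients of the Gauss map at a boundary branch point. No theorem of \cite{lopez} is used, and the role of his bridge principle is played by the following result (see Theorem \ref{th:fusion} for the precise statement):

\begin{quote}
{\bf Theorem III (Fusion)} {\em Consider finitely many nearly flat minimal discs bounded by the same smooth curve. Suppose that each has one boundary branch point, that these points are different, and that the curve is straight near them. Then any finite jets of the Gauss maps at the branch points can be varied freely and independently by small smooth deformations of the curve.}
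\end{quote}

Our curves are close to a plane lima\c con. The lima\c con bounds a whole family of flat discs, because a branch point can slide along its inner loop. We lift the curve out of the plane in such a way that a Cantor set of these discs survives. Three operations are used, and Theorem III allows each to be performed on one disc without losing the others. We can make a branch point flatter, we can split a very flat disc into two, and we can open a branch point into a small neck.

Several ingredients are borrowed. The sliding of branch points is the source of the forced Jacobi fields of \cite{bt}. Gulliver \cite{gulliver} discovered that a smooth Jordan curve can bound a minimal disc with an infinitely flat boundary branch point, and his example is the closest predecessor of the discs in Theorem II. The neck is a copy of one half of Enneper's surface, whose minimizing property is due to White \cite{white-enneper}. We do not claim that our discs have least area. The finiteness question for real analytic curves, and the existence of continuous families of solutions, are not decided here.

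\section{Preliminaries on curves and holomorphic functions}\label{sec:pre}

We identify $\R^3$ with $\C\times\R$, and write $e_1$ for the first coordinate vector.

\subsection{The model curve}

Fix a smooth closed curve $\gamma:\R/L\Z\to\C$, parameterized by arclength, and a number $c>0$ such that:
\begin{itemize}
\item $\gamma$ has non-negative curvature and total curvature $4\pi$;
\item $\gamma(\sigma)=\sigma$ for $|\sigma|\le c$, and along the remaining arc $\gamma\neq0$ and $\arg\gamma$ increases strictly from $0$ to $3\pi$;
\item $\gamma$ has exactly one double point, which is not on the segment $[-c,c]$.
\end{itemize}
To obtain it, start with the lima\c con $\{\zeta^2:|\zeta-\frac12|=1\}$. It has positive curvature, rotation number $2$ and one double point. Seen from the tip $\frac14$ of the inner loop, its argument is that of $(\zeta+\frac12)(\zeta-\frac12)$, which increases by $\pi+2\pi$. Replace a short arc about the tip by a convex arc with a straight middle part, and apply a rigid motion.

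The cube root of $\gamma$ with argument in $[0,\pi]$ bounds a smooth Jordan domain $D$ in the upper half plane. The set $\overline D$ is starshaped about $0$, and meets $\R$ in a segment $S$ centred at $0$. All our discs are defined on $\overline D$. The model is the flat disc $X_0(z)=(z^3,0)$.

The map $\Pi(\sigma,u)=(\gamma(\sigma)+iu_1\gamma'(\sigma),u_2)$ is a local diffeomorphism for small $u\in\R^2$. For a small smooth map $F:\R/L\Z\to\R^2$ let $\Gamma_F$ be the curve $\sigma\mapsto\Pi(\sigma,F(\sigma))$. Over $|\sigma|\le c$ this is the graph $x_1\mapsto(x_1,F(x_1))$. A map $Y:\partial D\to\R^3$ uniformly close to $X_0$ has a unique lift $Y=\Pi(\sigma_Y,u_Y)$ close to that of $X_0$. We put
$$\Phi_F(Y)=u_Y-F\circ\sigma_Y .$$
Thus $\Phi_F(Y)=0$ says that $Y$ maps $\partial D$ into $\Gamma_F$.

\subsection{Boundary problems and approximation}

Let $\alpha=1/4$, and let $A^m$ be the space of functions of class $C^{m,\alpha}(\overline D)$ which are holomorphic in $D$. We use two classical facts, valid for all $m\ge0$ (see \cite{gakhov}).
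\begin{enumerate}[(R1)]
\item The map $\omega\mapsto\im\omega|_{\partial D}$ is an isomorphism from $\{\omega\in A^m:\re\omega(0)=0\}$ onto $C^{m,\alpha}(\partial D)$.
\item Let $\tau:\partial D\to\{|z|=1\}$ be smooth with winding number $2$. Then $\eta\mapsto\im(\eta/\tau)$ maps $A^m$ onto $C^{m,\alpha}(\partial D)$. The kernel has real dimension $5$ and does not depend on $m$. Its non-zero elements have at most four zeros on $\partial D$, counted with multiplicity.
\end{enumerate}
If $\tau=1$ near $0$, the elements of this kernel are real on $S$ near $0$. They are then in linear bijection with their first five Taylor coefficients at $0$.

A function in $A^m$ which is real on a short interval $[-\rho,\rho]$ will be extended to $|z|<\rho$ by reflection. Its Taylor coefficients at $0$ are real, and are bounded in terms of its supremum norm.

The only approximation result we need is the following.

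\begin{lemma}\label{lem:cauchy}
Let $Q$ be a real polynomial and $n>\deg Q$. There is a function $W$, holomorphic in the upper half plane and smooth on its closure, which is real on $\R\setminus[1,2]$ and satisfies
$$W=Q+O(z^n)\ \mbox{at }0,\qquad |W^{(j)}(z)|\le C_j(1+|z|)^{-2-j}\quad(j\ge0).$$
\end{lemma}
\begin{proof}
Take $W(z)=\int\psi(x)(x-z)^{-1}dx$ with a real $\psi\in C_c^\infty(1,2)$. The conditions amount to $\int\psi=0$ and to prescribed values of $\int\psi\, x^{-l-1}dx$ for $0\le l<n$. They can be met because the powers of $x$ are linearly independent.
\end{proof}

\section{Preliminaries on minimal discs}\label{sec:discs}

Let $y=(P,p,g,\theta)$, where $P\in\R^3$, $p,g\in A^1$, and $\theta$ is a real polynomial of degree at most $1$. Define holomorphic functions $h,U,k$ by
\begin{equation}\label{eq:data}
h'=3z^2p,\qquad U'=gh'+\theta,\qquad k'=g^2h'+2g\theta,
\end{equation}
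with $h(0)=P_1+iP_2$, $U(0)=iP_3/2$ and $k(0)=0$. The harmonic map associated to $y$ is
$$Y=(h+\overline k,\ 2\,\im U),\qquad Y(0)=P.$$
We call $\theta$ the {\em defect}. If $\theta=0$ then $h'k'=U'^2$, which means that $Y$ is conformal. This is the Weierstrass representation. The metric is $|h'|(1+|g|^2)|dz|$ and the unit normal is
\begin{equation}\label{eq:normal}
N=\frac{(-2i\overline g,\ 1-|g|^2)}{1+|g|^2}.
\end{equation}
The second variation of area is $\int_D|\nabla f|^2-|\nabla N|^2f^2$, and the components of $N$ solve the Jacobi equation $\Delta f+|\nabla N|^2f=0$.

Fix a small $\eps_0>0$, depending only on $\gamma$.

\begin{definition}
An {\em admissible disc} is a map $X$ given by data $(P,p,g,0)$, where $p$ and $g$ are smooth on $\overline D$ and real on $S$ near $0$, and
\begin{equation}\label{eq:small}
|P|<\eps_0,\qquad \|p-1\|_{C^0}<\eps_0,\qquad \|g\|_{C^1}<\eps_0 .
\end{equation}
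Its {\em order} is the vanishing order of $g$ at $0$, and $b(X)=P_1$ is its {\em branch parameter}. Distances between admissible discs are measured with the three norms in (\ref{eq:small}).
\end{definition}

An admissible disc is an immersion away from $0$ and has $N_3>1/2$. We record three facts.

\begin{enumerate}[(a)]
\item Away from $0$ the unit tangent of $X|_{\partial D}$ is close to that of $X_0|_{\partial D}$. Hence $\sigma_X$ is a homeomorphism with positive derivative away from $0$, and its inverse is H\"older continuous with exponent $1/3$. So $\Phi_F(X)=0$ for a unique $F$, and we say that $X$ {\em spans} $F$. This $F$ is constant near $b(X)$, hence smooth. If the data vary continuously in $A^m$ and stay real on a fixed interval about $0$, then $F$ varies continuously in $C^m$.

\item The set $\sigma_X^{-1}([-c/2,c/2])$ lies in the interior of $S$. For an interval $\cO\subset(-c/2,c/2)$, the map $F$ is constant on $\cO$ if and only if $p$ and $g$ are real on $\sigma_X^{-1}(\cO)$. Indeed, constancy means $\im(h'-k')=\im U'=0$ there. Then $0=\im(h'k')=\im h'\cdot\re(h'+k')$, and the last factor is positive away from $0$. The converse is clear.

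\item Suppose that $p,g\in A^1$ are real near $0$, that (\ref{eq:small}) holds, that $\theta=0$, and that $\Phi_F(Y)=0$ with $F$ smooth. Then $Y$ is smooth on $\overline D$ by boundary regularity \cite{hil}, so $Y$ is an admissible disc.
\end{enumerate}

\subsection{Deformations of a branched disc}

Let $X$ be an admissible disc of order at least $1$, with data $y_0$, spanning $F_0$. Choose a short open interval $\cO\ni b(X)$ on which $F_0$ is constant, and a short interval $I=[-\rho,\rho]$ with $\sigma_X(I)\subset\cO$. For $m\ge1$ consider the Banach spaces
$$\cE^m=\{(P,p,g,\theta):\ p,g\in A^m\mbox{ real on }I\},\qquad
\cF^m=\{F\in C^{m+4}:\ F\mbox{ constant on }\cO\}.$$
Put $e(y)=(P_1,p(0),p'(0))\in\R^3$. For $y\in\cE^m$ the set $Y(I)$ lies on a line parallel to $e_1$. Therefore
$$\Psi(y,F)=(\Phi_F(Y),e(y))$$
is a $C^1$ map from a neighbourhood of $(y_0,F_0)$ in $\cE^m\times\cF^m$ to the space
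$$\{f\in C^{m+1,\alpha}(\partial D,\R^2):\ f\mbox{ constant on }I\}\times\R^3.$$

For $y$ near $y_0$, the function $w=(h-h(0))^{1/3}$ with $w'(0)>0$ is a coordinate on $|z|<\rho$. It is close to $z$ because $p$ is close to $1$. Let $j_n(y)\in\R^{n+2}$ be the list of the coefficients of $w^{-2},w^{-1},\dots,w^{n-1}$ in the Laurent expansion of
$$U'/h'=g+\theta/h'.$$
By Cauchy's formula $j_n$ is a $C^1$ function of $y$. Its first two entries vanish if and only if $\theta=0$. All its entries vanish if and only if, in addition, $g=O(z^n)$.

\begin{proposition}\label{pro:chart}
The partial derivative $D_y\Psi(y_0,F_0)$ is an isomorphism. Moreover, if it sends $\dot y$ to $(f,0)$, then
\begin{equation}\label{eq:weak}
|dj_n(\dot y)|\le C\,\|f\|_{C^{\alpha}(\partial D)},
\end{equation}
where $C$ depends only on $X$, $I$ and $n$.
\end{proposition}
\begin{proof}
Write $\eta,\upsilon,\kappa$ for the variations of $h,U,k$. From (\ref{eq:data}),
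\begin{equation}\label{eq:lin}
\upsilon'=g\eta'+h'\dot g+\dot\theta,\qquad \kappa'=2g\upsilon'-g^2\eta' .
\end{equation}
Set $\omega=\upsilon-g\eta$ and $\chi=-2\int_0^zg'\omega$. Since $g(0)=0$, we have $\re\omega(0)=0$ and $\kappa=g^2\eta+2g\omega+\chi$. So the variation of $Y$ is
$$V=T(\eta)+(\overline{2g\omega+\chi},\ 2\,\im\omega),\qquad T(\eta)=(\eta+\overline{g^2\eta},\ 2\,\im(g\eta)).$$
At each point $T$ maps $\C$ conformally onto the tangent plane, with factor $1+|g|^2$. The tangent line of $\Gamma_{F_0}$ is spanned by $T(\tau)$, where $\tau$ is the unit tangent of the plane curve $h|_{\partial D}$. The function $\tau$ is smooth, equals $1$ on $I$, and has winding number $2$.

Prescribing $d\Phi_{F_0}(V)=f$ is the same as prescribing the products of $V$ with $N$ and $T(i\tau)$ along $\partial D$. By (\ref{eq:normal}) these are
\begin{align}
\langle V,N\rangle&=2\,\im\omega+\frac{2\,\im(\overline g\chi)}{1+|g|^2},\label{eq:n}\\
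\langle V,T(i\tau)\rangle&=(1+|g|^2)^2\,\im(\eta/\tau)+\langle(\overline{2g\omega+\chi},2\,\im\omega),T(i\tau)\rangle .\label{eq:t}
\end{align}
As an operator on $\omega\in A^0$, the last term of (\ref{eq:n}) has norm $O(\eps_0^2)$. By (R1), equation (\ref{eq:n}) has a unique solution $\omega\in A^0$, and $\|\omega\|_{A^0}\le C\|f\|_{C^\alpha}$. Since $\chi$ is one derivative smoother than $\omega$, repeated use of (R1) gives $\omega\in A^{m+1}$. By (R2), equation (\ref{eq:t}) then has a solution $\eta\in A^{m+1}$, unique up to the five dimensional kernel.

On $I$ we have $f=(V_2,V_3)$, and this is constant. Hence $\im\upsilon'=\im(\eta'-\kappa')=0$ on $I$, and (\ref{eq:lin}) gives $(1+g^2)\,\im\eta'=0$. So $\eta'$ and $\upsilon'$ are real on $I$. There is exactly one choice of $\eta$ with $\eta'(0)=\eta''(0)=0$ and with prescribed values of $\re\eta(0)$, $\eta'''(0)$ and $\eta''''(0)$, that is, with prescribed $de(\dot y)$. We recover $\dot P$ from $\eta(0)$ and $\upsilon(0)$, and $\dot p=\eta'/3z^2$. Finally $\dot g$ and $\dot\theta$ are the quotient and the remainder of the division of $\upsilon'-g\eta'$ by $h'$ at $0$. No regularity is lost in these divisions, because the functions extend holomorphically across $I$. This proves the first assertion.

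Now let $de(\dot y)=0$. By (R2) with $m=0$ we can write $\eta=\eta_1+\eta_0$, where $\|\eta_1\|_{A^0}\le C\|f\|_{C^\alpha}$ and $\eta_0$ is in the kernel. The imaginary part of $\eta_1$ is constant on $I$, so its Taylor coefficients are $O(\|f\|_{C^\alpha})$. The real parts of the first five coefficients of $\eta$ vanish, so $\eta_0$ satisfies the same bound. Thus $\eta$ and $\upsilon$ are $O(\|f\|_{C^\alpha})$ in $A^0$, and (\ref{eq:weak}) follows from the Cauchy estimates.
\end{proof}

By the implicit function theorem, for $(F,e)$ near $(F_0,e(y_0))$ there is a unique $y(F,e)$ near $y_0$ with $\Psi(y(F,e),F)=(0,e)$. It depends on $(F,e)$ in a $C^1$ way, and
\begin{equation}\label{eq:lip}
\|y-y(F,e(y))\|_{\cE^m}\le C\,\|\Phi_F(Y)\|_{C^{m+1,\alpha}}
\end{equation}
for all $(y,F)$ near $(y_0,F_0)$. By uniqueness, the solutions obtained for different $m$, $I$ and $\cO$ agree near the base point whenever both are defined. We take $m=1$ unless stated otherwise, and write
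$$J(F)=j_n\big(y(F,e(y_0))\big).$$
If $F$ is smooth and $J(F)=0$, then by (c) $F$ is spanned by an admissible disc of order at least $n$. This disc is close to $X$ and has the same branch parameter.

\section{Fusion theorems for minimal discs}\label{sec:fusion}

A {\em configuration} is a finite family $X_1,\dots,X_q$ of admissible discs which span the same $F_0$ and have pairwise different branch parameters $b_1,\dots,b_q$. It comes with integers $n_i\ge1$ such that $X_i$ has order at least $n_i$. We write $J_i$ for the map $J$ associated to $X_i$ and $n_i$. Thus $J_i(F_0)=0$.

\begin{theorem}[Fusion]\label{th:fusion}
Given a configuration, there are intervals $\cO_i\ni b_i$ with disjoint closures and a family $F_s$, defined for $s=(s_1,\dots,s_q)$ near $0$ in $\prod_i\R^{n_i+2}$ and equal to $F_0$ at $s=0$, such that
$$J_i(F_s)=s_i,\qquad i=1,\dots,q.$$
The family is continuous with values in a finite dimensional affine space of smooth maps, all of which are constant near each $\overline{\cO_i}$.
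\end{theorem}
\begin{proof}
Let $\mathcal V$ be the space of smooth maps $\varphi:\R/L\Z\to\R^2$ which are constant near every $b_i$. For $\varphi\in\mathcal V$ the derivative $dJ_i(\varphi)$ at $F_0$ is well defined. It equals $dj_{n_i}(\dot y)$, where $D_y\Psi(\dot y)=(\varphi\circ\sigma_{X_i},0)$. It is enough to prove that $(dJ_1,\dots,dJ_q)$ is onto. We can then choose a finite dimensional subspace of $\mathcal V$ which is mapped bijectively, choose the $\cO_i$ accordingly, and apply the inverse function theorem.

Fix $i$, and let $h,g$ refer to $X_i$. Fix $l\in\{0,\dots,n_i+1\}$. By Lemma \ref{lem:cauchy} take $W=z^l+O(z^{n_i+2})$, and put $W_r(z)=r^lW(z/r)$ for small $r>0$. Consider the variation of $X_i$ given by
$$\dot P=0,\qquad\dot p=0,\qquad h'\dot g+\dot\theta=W_r .$$
Its vector field is
$$V_r=\Big(\overline{2\textstyle\int_0^zgW_r},\ 2\,\im\textstyle\int_0^zW_r\Big).$$
Define $\varphi_r$ by $\varphi_r\circ\sigma_{X_i}=d\Phi_{F_0}(V_r)$. By (b), and because $W_r$ is real on $\R\setminus[r,2r]$, the map $\varphi_r$ is constant near $b_i$. For the same reason it is constant on a neighbourhood of each $b_j$, $j\ne i$, which does not depend on $r$. So $\varphi_r\in\mathcal V$.

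The vector $dJ_i(\varphi_r)$ lists the Laurent coefficients of $W_r/h'=z^l/h'+O(z^{n_i})$. It does not depend on $r$, and as $l$ varies these vectors form a basis of $\R^{n_i+2}$.

On the other hand $|W_r|\le C(1+|z|/r)^{-2}$, so $|V_r|\le Cr$ and $|dV_r|\le C$. Hence $\|V_r\|_{C^{3/4}}\le Cr^{1/4}$. Since $\sigma_{X_i}^{-1}$ is H\"older continuous with exponent $1/3$, we get $\|\varphi_r\|_{C^{1/4}}\le Cr^{1/4}$. Now (\ref{eq:weak}), applied to $X_j$, shows that $dJ_j(\varphi_r)\to0$ as $r\to0$ for $j\neq i$.

Letting $i$ and $l$ vary, we obtain vectors in the image of $(dJ_1,\dots,dJ_q)$ which converge to a basis. The image is therefore the whole space.
\end{proof}

Given $m$, the data of the deformed discs are continuous in $s$ with values in $\cE^m$ when $s$ is small enough. The next corollary lets us modify $X_1$ by hand and then recover the other discs.

\begin{corollary}\label{co:repair}
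Fix a small $s_1$ and a small closed ball $\Lambda$ centred at $0$ in the space of the variables $\lambda=(s_2,\dots,s_q)$. For $r>0$ let $F^r_\lambda$ be smooth maps, constant on $\cO_2,\dots,\cO_q$, which depend continuously on $\lambda\in\Lambda$ in $C^5$. Assume that $F^r_\lambda\to F_{(s_1,\lambda)}$ in $C^5$ as $r\to0$, uniformly in $\lambda$. Then for each small $r$ there is $\lambda\in\Lambda$ with $J_j(F_\lambda^r)=0$ for all $j\ge2$.
\end{corollary}
\begin{proof}
The map $\lambda\mapsto\lambda-(J_j(F^r_\lambda))_{j\ge2}$ tends to $0$ uniformly. For small $r$ it has a fixed point in $\Lambda$, by Brouwer's theorem.
\end{proof}

\subsection{Three operations on a configuration}

In the next three lemmas a configuration and an integer $\nu\ge5$ are given. We say that $X_1$ {\em can be replaced} by certain discs if there are smooth maps $F$, arbitrarily close to $F_0$ in $C^\nu$, with two properties. First, $\Gamma_F$ bounds those discs. Second, $F$ is spanned by admissible discs of orders at least $n_2,\dots,n_q$ which are arbitrarily close to $X_2,\dots,X_q$.

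\begin{lemma}[Flattening]\label{lem:raise}
Suppose that $n_1\ge3\nu$, and let $n'$ be any positive integer. Then $X_1$ can be replaced by an admissible disc of order at least $n'$, arbitrarily close to $X_1$.
\end{lemma}
\begin{proof}
Write $n=n_1$. Apply Theorem \ref{th:fusion} with $s_1=0$ and $\lambda\in\Lambda$, where $\Lambda$ is small. Let $(P,p,g)$ be the data of the corresponding deformation of $X_1$. They are continuous in $\lambda$ in $A^{\nu}$, and $g=O(z^n)$. All estimates below are uniform in $\lambda$.

By Lemma \ref{lem:cauchy} take $W=1+O(z^{n'})$, and set
$$g_r(z)=g(z)\big(1-W(z/r)\big).$$
Then $g_r\to g$ in $C^1(\overline D)$, and in $C^{\nu}$ away from $0$. So for small $r$ the data $(P,p,g_r)$ define an admissible disc $X^r$ of order at least $n'$. Let it span $F^r_\lambda$. By (b) this map is constant on $\cO_2,\dots,\cO_q$. Outside any neighbourhood of $b_1$ it converges to $F_{(0,\lambda)}$ in $C^\nu$, and it converges uniformly everywhere.

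It remains to estimate its derivatives near $b_1$, where $F_{(0,\lambda)}$ is constant. For $x\in I$, let $x_1(x)$ be the first coordinate of $X^r(x)$. Then
$$\frac{dx_1}{dx}=3x^2p\,(1+\re g_r^2),\qquad
\frac{dF^r_\lambda}{dx_1}=\frac{(-\im g_r^2,\ 2\,\im g_r)}{1+\re g_r^2}.$$
The second expression vanishes outside $[r,2r]$. On $[r,2r]$ its $j$-th derivative in $x$ is $O(r^{n-j})$, and the $j$-th derivative of $(dx_1/dx)^{-1}$ is $O(r^{-2-j})$. Therefore
$$\frac{d^{j+1}F^r_\lambda}{dx_1^{j+1}}=O(r^{n-3j}).$$
This tends to $0$ for $j<\nu$. Hence $F^r_\lambda\to F_{(0,\lambda)}$ in $C^\nu$, and Corollary \ref{co:repair} completes the proof.
\end{proof}

\begin{lemma}[Splitting]\label{lem:split}
Let $n\equiv1\pmod 3$ be positive, and suppose that $n_1=2n+2$. Then $X_1$ can be replaced by two admissible discs of order at least $n$, arbitrarily close to $X_1$, with different branch parameters.
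\end{lemma}
\begin{proof}
Put $M=2n+2$. Let $r>0$ be small, put $t=r^3$, and let $\xi=(\xi_n,\dots,\xi_{M-1})$ range over the closed unit ball. In Theorem \ref{th:fusion} take $s_2=\dots=s_q=0$. For $s_1$ take the vector whose entry at $w^l$ is
$$G_l=r^{M-l-1/2}\,\xi_l\qquad(n\le l<M),$$
and whose other entries vanish. Note that $s\to0$ as $r\to0$.

Let $X$ be the corresponding deformation of $X_1$, with data $(P,p,g)$ and functions $h,U,k,w$. It is admissible, has order at least $n$, and spans $F_s$. Near $0$ we have $g=G(w)=\sum_{l\ge n}G_lw^l$, where $G$ is uniformly bounded on a fixed disc. We shall choose $\xi$ so that $F_s$ is also spanned by a second disc, with branch parameter about $b_1+t$. All objects below are continuous in $\xi$, and all estimates are uniform in $\xi$.

\medskip\noindent{\em Step 1: sliding the branch point of $h$.}
The data $(P,p,0)$ define a flat admissible disc. As $r\to0$ it converges to the flat disc obtained in the same way from $X_1$. Apply Proposition \ref{pro:chart} at that limit, with $m=2$ and the same $I$. We get a solution with the same boundary curve as $(P,p,0)$ and with $e=(P_1+t,p(0),p'(0))$. Its third coordinate is constant on $\partial D$, so its function $U$ is constant, and its $g$ and $\theta$ vanish.

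The solution is thus a holomorphic function $h_t$, with $h_t'=3z^2p_t$ and $h_t(0)=h(0)+t$, which maps $\partial D$ onto the curve $h(\partial D)$. Moreover $p_t-p\to0$ in $A^2$.

On $\{z\in\overline D:|z|\ge\rho/4\}$ the map $h$ is a local diffeomorphism. There the equation $h\circ\phi=h_t$ defines a holomorphic map $\phi$ into $\overline D$. It tends to the identity in $C^{3,\alpha}$, and sends points of $\partial D$ to $\partial D$. By reflection it extends to the annulus $\mathcal A=\{\rho/4\le|z|\le3\rho/4\}$. In the coordinate $\zeta=(h_t-h_t(0))^{1/3}$ we have
$$w\circ\phi=\zeta\,(1+t\zeta^{-3})^{1/3}\qquad\mbox{on }\mathcal A.$$

\medskip\noindent{\em Step 2: transplanting the Gauss map.}
On $\mathcal A$,
$$g\circ\phi=\sum_{l\ge n}\sum_{i\ge0}G_l\binom{l/3}{i}r^{3i}\zeta^{l-3i}=\sum_{a\in\Z}c_a\zeta^a .$$
The binomial coefficients are at most $2^l$ in absolute value. Separating the terms with $l<M$ from those with $l\ge M$, we find
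\begin{equation}\label{eq:coef}
c_a=r^{M-a-1/2}\big((K\xi)_a+O(r^{1/2})\big),\qquad -2\le a<n .
\end{equation}
Here $K_{al}=\binom{l/3}{(l-a)/3}$ if $l\equiv a\pmod3$, and $K_{al}=0$ otherwise. In the same way, the sum of the terms with $a\le-3$ is $O(E)$ on $\mathcal A$, where
$$E=r^{M+5/2}.$$

The square matrix $K$ is invertible. It splits into three square blocks, indexed by $d\in\{-2,-1,0\}$, in which $a=3j+d$ with $0\le j\le(n-1)/3$ and $l=3i+d$. The entries of a block are
$$\binom{i+d/3}{i-j}=\frac{\Gamma(i+1+d/3)}{i!}\cdot\frac{i(i-1)\cdots(i-j+1)}{\Gamma(j+1+d/3)},$$
where $\Gamma$ is Euler's function. Up to positive row and column factors, these are the values of monic polynomials of degrees $j=0,1,\dots$ at distinct points $i$. The determinant is therefore a non-zero multiple of a Vandermonde determinant.

Now expand $g\circ\phi$ on $\mathcal A$ in powers of $z$, and let $R$ be the sum of the terms with exponent at most $-3$. The terms $c_a\zeta^a$ with $a\ge-2$ do not contribute to $R$. Hence $R$ and its derivatives are $O(E)$ on $|z|\ge\rho/2$. Also $R$ is real on $\R$. The function $g\circ\phi-R$ extends to $\overline D$ with at most a double pole at $0$, so we can write
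$$g\circ\phi-R=\tilde g+\tilde\theta/h_t' .$$
Here $\tilde g\in A^1$ is real on $I$, and $\tilde\theta$ is a real polynomial of degree at most $1$. By (\ref{eq:coef}), $\tilde\theta=O(r^{M+1/2})$. By the maximum principle $\tilde g$ converges in $A^1$ to the Gauss map of $X_1$.

\medskip\noindent{\em Step 3: an approximate solution.}
Put $\tilde y=(\tilde P,p_t,\tilde g,\tilde\theta)$, with functions $\tilde h,\tilde U,\tilde k$ and map $\tilde Y$. We take
$$\tilde P=\big(P_1+t+k(\phi(z_0))-\tilde k(z_0),\ P_2,\ P_3\big),\qquad z_0=\rho/2,$$
so that $\tilde Y(z_0)=X(\phi(z_0))$. On $|z|\ge\rho/2$ we have $\tilde h'=(h\circ\phi)'$ and
$$\tilde U'=(g\circ\phi-R)\,h_t',\qquad \tilde k'=(g\circ\phi-R)^2h_t'-\tilde\theta^2/h_t' .$$
These differ from $(U\circ\phi)'$ and $(k\circ\phi)'$ by $O(E)$. So $\tilde Y-X\circ\phi=O(E)$ in $C^{2,\alpha}$ on this region. On $I$, the map $\tilde Y$ takes values in the straight part of $\Gamma_{F_s}$. Consequently
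\begin{equation}\label{eq:error}
\|\Phi_{F_s}(\tilde Y)\|_{C^{2,\alpha}(\partial D)}=O(E).
\end{equation}

To locate $\tilde P_1$, consider the circle $|\zeta|=3\rho/5$. On it $k\circ\phi-\tilde k$ equals $k(\phi(z_0))-\tilde k(z_0)+O(E)$. The mean value of $\tilde k$ is $\tilde k(0)=0$. Regarding $k$ as a function of $w$, we have $dk/dw=3w^2G^2$, and so
$$k\circ\phi=k(\zeta)+t\,G(\zeta)^2+O(t^2).$$
This has mean value $O(t^2)$, since $G(0)=0$. Thus $\tilde P_1=P_1+t+o(t)$. In particular $\tilde P_1\neq P_1$, and $\tilde y$ converges in $\cE^1$ to the data of $X_1$.

\medskip\noindent{\em Step 4: the exact solution.}
Let $y=y(F_s,e(\tilde y))$. By (\ref{eq:lip}) and (\ref{eq:error}), $y-\tilde y=O(E)$. The entries of $j_n(\tilde y)$ are $c_a+O(E)$, hence so are those of $j_n(y)$. Since $a\ge-2$ we have $E=o(r^{M-a-1/2})$. By (\ref{eq:coef}), the continuous map
$$\xi\longmapsto\big(r^{a+1/2-M}\,j_n(y)_a\big)_{-2\le a<n}$$
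converges uniformly to $K\xi$ as $r\to0$. For small $r$ it has a zero in the unit ball, by Brouwer's theorem. For that $\xi$, the data $y$ define an admissible disc of order at least $n$ which spans $F_s$. Its branch parameter is $\tilde P_1\ne b(X)$.
\end{proof}

Let $\B\subset\R^3$ be a closed ball. A {\em $\B$-disc} is a strictly stable minimal disc, immersed up to the boundary, on which $N_3$ takes both signs and which maps the set $\{N_3\le1/2\}$ into the interior of $\B$.

A strictly stable immersed disc has no Jacobi field vanishing on the boundary. By the implicit function theorem it persists, with a $C^2$ small change, under $C^5$ small changes of the boundary curve (see \cite{white-space}). So the condition that $\Gamma_F$ bounds a $\B$-disc is $C^5$ open among smooth $F$.

\begin{lemma}[Opening]\label{lem:neck}
Suppose that $n_1=2$, and let $\B$ be a ball centred at $X_1(0)$. Then $X_1$ can be replaced by a $\B$-disc.
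\end{lemma}
\begin{proof}
Apply Theorem \ref{th:fusion} with $s_1=(0,0,0,a)$, where $a<0$ is small, and with $\lambda\in\Lambda$. The deformation of $X_1$ has data $(P,p,g)$ with $g(0)=0$ and $g'(0)<0$. For $r>0$ replace $g$ by $g_r=g+r/z$, that is, take
$$h'=3z^2p,\qquad U'=3zp\,(zg+r),\qquad k'=3p\,(zg+r)^2 .$$
This defines a conformal minimal map $Y^r$ with metric $3|p|(|z|^2+|zg+r|^2)|dz|$. It is an immersion on all of $\overline D$. It maps $I$ monotonically into the same line as before, and $g_r$ is real wherever $z$ and $g$ are. So its boundary curve is $\Gamma_{F^r_\lambda}$, where $F^r_\lambda$ is constant on $\cO_2,\dots,\cO_q$ and converges to $F_{(s_1,\lambda)}$ in $C^\nu$, uniformly in $\lambda$. Choose $\lambda$ by Corollary \ref{co:repair}.

We have $N_3(0)=-1$, and $N_3>1/2$ outside a set $|z|\le Cr$. It remains to prove strict stability for small $r$.

Let $H=D\cap\{|z|<\rho_1\}$ and $\Sigma=D\cap\{|z|=\rho_1\}$. Near $0$ the function $-\im g/\im z$ is smooth and positive. Choose $\rho_1$, independently of $\lambda$, so small that it is positive on $\overline H$ and that
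$$\partial_{|z|}\log\frac{-\im g}{1-|g|^2}=\frac1{\rho_1}+O(1)>\frac1{2\rho_1}\quad\mbox{on }\Sigma.$$
Since $-\im(r/z)=r\,\im z/|z|^2$, formula (\ref{eq:normal}) shows that the normal of $Y^r$ has $N_1>0$ on $H\cup\Sigma$. For small $r$ it also has $N_3>0$ on $\overline D\setminus\{|z|<\rho_1\}$, and $\partial_{|z|}\log(N_1/N_3)>0$ on $\Sigma$.

Let $f\in C_c^\infty(D)$. Integrate by parts with the Jacobi function $N_1$ on $H$, and with $N_3$ on $D\setminus H$. This gives
\begin{align*}
\int_D|\nabla f|^2-|\nabla N|^2f^2={}&\int_HN_1^2\Big|\nabla\frac f{N_1}\Big|^2+\int_{D\setminus H}N_3^2\Big|\nabla\frac f{N_3}\Big|^2\\
&+\int_\Sigma f^2\,\partial_{|z|}\log\frac{N_1}{N_3}.
\end{align*}
All three terms are non-negative. By density, the second variation is bounded below by the middle term for all $f\in H^1_0(D)$. That term is positive for the first Dirichlet eigenfunction, which is positive in $D$ and vanishes on $\partial D$. Hence the first eigenvalue is positive.
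\end{proof}

\subsection{Smooth curves with uncountably many minimal discs}

The flat discs bounded by $\gamma$ all have the same image. The next lemma rules out this coincidence for our discs.

\begin{lemma}\label{lem:image}
Let $X$ and $X'$ be admissible discs bounded by the same Jordan curve, with different branch parameters. If the order $n$ of $X$ is finite and not divisible by $3$, then their images are different.
\end{lemma}
\begin{proof}
Let $P=X(0)$. The map $X'$ is an immersion at each preimage of $P$, so there are finitely many. It is real analytic near each of them; at the preimage on $\partial D$ this follows from (b) by reflection. Near $P$, the image of $X'$ is thus contained in finitely many real analytic graphs $x_3=f_i(x_1,x_2)$.

Suppose that the images agree. The product of the real analytic functions $(x_3-f_i(x_1,x_2))\circ X$ then vanishes near $0$, so one factor vanishes identically. Now
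$$X-P=\big(w^3+O(|w|^4),\ a\,\im w^{n+3}+O(|w|^{n+4})\big),\qquad a\ne0.$$
The first component shows that $f_i(x_1,x_2)\circ X-P_3$ is either zero or vanishes to an order divisible by $3$. The second shows that it vanishes to order exactly $n+3$. This is a contradiction.
\end{proof}

We can now prove Theorems I and II.

\begin{theorem}\label{th:main}
For every $\eps>0$ there is a smooth Jordan curve $\Gamma\subset\R^3$, of total curvature less than $4\pi+\eps$, which bounds:
\begin{enumerate}[(i)]
\item strictly stable minimal discs $Y_1,Y_2,\dots$, immersed up to the boundary;
\item stable minimal discs $X_\beta$, $\beta\in\{0,1\}^{\mathbb N}$, each immersed except for one boundary branch point.
\end{enumerate}
All these discs have pairwise different images.
\end{theorem}
\begin{proof}
Put $m_j=3j+16$. For each $j\ge0$ we construct a smooth map $F_j$ and a closed ball $\B_j$ (the latter for $j\geq 1$) such that:
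\begin{enumerate}[(1)]
\item $\Gamma_{F_j}$ is a Jordan curve of total curvature less than $4\pi+\eps$;
\item $F_j$ is spanned by a configuration $\{X_\beta:\beta\in\{0,1\}^j\}$ of discs of order at least $m_j$, with pairwise different images;
\item $\B_1,\dots,\B_j$ are pairwise disjoint and contain none of the points $X_\beta(0)$, and $\Gamma_{F_j}$ bounds a $\B_i$-disc for each $i\le j$.
\end{enumerate}

{\em The first curve.} Let $z_1,z_2\in\partial D$ be the two preimages of the double point of $\gamma$. The numbers $z_1,\overline z_1,z_2,\overline z_2$ are distinct and non-zero, so $\im z_1^l\neq\im z_2^l$ for some $l\ge19$. The data $(0,1,az^{l-3})$ define the disc
$$\big(z^3+O(a^2),\ 6a\,l^{-1}\,\im z^l\big).$$
As $a\to0$ its boundary curve tends smoothly to $\gamma$. For small $a\ne0$ the curve is embedded, because the third coordinate separates points near $z_1$ from points near $z_2$. This gives (1)--(3) for $j=0$.

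{\em The tolerances.} Suppose that stage $j$ has been built. Choose $\delta_j>0$, with $\delta_j\le\delta_{j-1}/2$ if $j\ge1$, so small that the following hold.
\begin{itemize}
\item Every smooth $F$ within $2\delta_j$ of $F_j$ in $C^5$ satisfies (1), and $\Gamma_F$ bounds a $\B_i$-disc for each $i\le j$.
\item All data within $2\delta_j$ of those of some $X_\beta$ satisfy (\ref{eq:small}), and have $P$ outside $\B_1,\dots,\B_j$.
\item Data within $2\delta_j$ of those of two different discs $X_\beta$, $X_{\beta'}$ define maps with different images.
\end{itemize}
The last condition can be met because different compact sets are at positive Hausdorff distance.

{\em The inductive step.} We perform finitely many operations, each so small that the total change of $F_j$ in $C^{j+5}$, and of each disc, is less than $\delta_j$. Put $\nu=j+5$ and $n=m_{j+1}+3$. Note that $m_j\ge3\nu$ and that $n\equiv2n+2\equiv1\pmod3$.

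First apply Lemma \ref{lem:raise} to each disc in turn, until all have order at least $4n+6$. Next apply Lemma \ref{lem:split} to each disc, obtaining two discs of order at least $2n+2$, and apply it again to one of the two. Each $X_\beta$ has now been replaced by three nearby discs of order at least $n$, and all branch parameters are different. Call two of them $X_{\beta0}$ and $X_{\beta1}$. Of the remaining discs keep one and forget the others.

Choose a small ball $\B_{j+1}$ centred at the branch point of this spare disc. We take it disjoint from the earlier balls and from the other branch points. By Lemma \ref{lem:neck}, replace the spare disc by a $\B_{j+1}$-disc.

Finally apply Theorem \ref{th:fusion} with all $n_i=m_{j+1}+1$ and all $s_i=(0,\dots,0,a)$. Here $a\neq0$ is so small that the $\B_{j+1}$-disc persists and the branch points stay outside $\B_{j+1}$. The discs $X_{\beta0},X_{\beta1}$ now have order exactly $m_{j+1}$, which is not divisible by $3$. By Lemma \ref{lem:image} their images are pairwise different. This completes stage $j+1$.

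{\em The limit.} Since $\|F_{j+1}-F_j\|_{C^{j+5}}<\delta_j$ for all $j$, the maps $F_j$ converge in every $C^\nu$ to a smooth map $F$. It lies within $2\delta_j$ of $F_j$ in $C^5$ for every $j$. So $\Gamma=\Gamma_F$ is a smooth Jordan curve of total curvature less than $4\pi+\eps$, and it bounds a $\B_i$-disc $Y_i$ for every $i$.

Let $\beta\in\{0,1\}^{\mathbb N}$. The data of the discs indexed by the initial segments of $\beta$ converge to data satisfying (\ref{eq:small}). These define a conformal harmonic map $X_\beta\in C^1(\overline D)$ with $\Phi_F(X_\beta)=0$, whose differential vanishes only at $0$. As in (a), $\sigma_{X_\beta}$ is a homeomorphism. So $X_\beta$ is a minimal disc bounded by $\Gamma$. It is stable because the Jacobi function $N_3$ is positive. By the choice of the $\delta_j$, different sequences $\beta$ give different images.

It remains to distinguish $Y_i$ from the other discs. It has a non-empty open piece on which $|N_3|<1/2$, and this piece is mapped into $\B_i$. Every other disc in (i) or (ii) has $N_3>1/2$ at all points mapped into $\B_i$. Such a disc is transverse to the piece at its immersed points, so it meets the piece in a set of zero area. Hence its image is not that of $Y_i$.
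\end{proof}

\end{document}
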